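\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Monge--Amp\`ere metrics on polytopes]{Monge--Amp\`ere metrics on polytopes are singular only in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every stable pair of polytopes, in every dimension and without symmetry, we show that optimal transport between the boundaries defines a Monge--Amp\`ere metric which is smooth outside a set of Hausdorff codimension two and whose completion is a sphere. This is the structure predicted by Kontsevich--Soibelman and Gross--Wilson for limits of Calabi--Yau hypersurfaces.
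\end{abstract}
\maketitle

\section{Main results}

Let $M$ and $N$ be dual lattices of rank $d+1\ge3$, and let $P\subset M_\R$ and $Q\subset N_\R$ be convex polytopes with nonempty interiors and rational facet normals. Write $A$ and $B$ for their boundaries. A facet $\sigma$ of $P$ has a primitive outer normal $n_\sigma\in N$, a facet $\tau$ of $Q$ has a primitive outer normal $m_\tau\in M$, and we assume that
\begin{equation}\label{refl}
\ip{m_\tau}{n_\sigma}\le1\qquad\text{for all }\sigma,\tau .
\end{equation}
The lattices induce measures $\mu$ on $A$ and $\nu$ on $B$, which have equal mass after a dilation of $Q$. This paper concerns the problem of maximizing
\begin{equation}\label{OT}
\int_{A\times B}\ip{m}{n}\,d\gamma
\end{equation}
among measures $\gamma$ with marginals $\mu$ and $\nu$.

The problem comes from mirror symmetry. Kontsevich and Soibelman \cite{KS01} and Gross and Wilson \cite{GW00} conjectured that maximally degenerating Calabi--Yau $d$-folds with full holonomy collapse, after rescaling, to a metric space homeomorphic to $S^d$. Outside a closed set of Hausdorff codimension two, this space should be an integral affine manifold with a smooth Monge--Amp\`ere metric. For the toric hypersurfaces $\{1+\sum_m t^{\lambda(m)}z^m=0\}$, the relevant data are a reflexive polytope $P$ and
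\[
Q=Q_\lambda:=\{n\mid \ip{m}{n}\le\lambda(m)\text{ for all }m\in P\cap M\setminus\{0\}\},\qquad\lambda>0,
\]
and these satisfy \eqref{refl}. Following Li's work on the Fermat family \cite{Li22}, weak solutions of the limiting Monge--Amp\`ere equation were obtained from \eqref{OT} in \cite{HJMM24, Li24, AH23}. Andreasson and Hultgren \cite{AH23} showed that their equation is solvable exactly when the pair $(P,Q)$ is \emph{stable}, which means that some maximizer charges only pairs of facets with equality in \eqref{refl}.

This leaves the question of whether the weak solution has the conjectured structure. Local theory cannot decide it: solutions of $\det D^2u=1$ can have singular sets of dimension $d-1$ \cite{Moo15}. Moreover, in the absence of symmetry the singular set of the affine structure is itself a free boundary \cite{AH23}. We answer the question affirmatively for all stable pairs. The terms in the statement are defined in Section~\ref{sec:prelim}.

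\begin{thm}\label{main}
Suppose that $(P,Q)$ satisfies \eqref{refl} and is stable. Let $\gamma$ be a maximizer as in Definition~\ref{def:stable}, and let $\phi$ be a Kantorovich potential on $A$.
\begin{enumerate}
\item The plan $\gamma$ is induced by a homeomorphism $T:A\to B$.
\item There is a closed set $Z\subset A$, disjoint from the open facets, such that $A_0:=A\setminus Z$ is connected and carries an integral affine structure and a smooth Monge--Amp\`ere metric $g$. On each open facet these are the given affine structure and $D^2\phi$.
\item The inclusion of $A_0$ into the metric completion of $(A_0,g)$ extends to a homeomorphism from $A\cong S^d$ onto the completion.
\item In the completed metric, $Z$ is a finite union of Lipschitz images of bounded subsets of $\R^{d-2}$. In particular $\mathcal H^{d-2}(Z)<\infty$.
\end{enumerate}
\end{thm}

The hypotheses are symmetric in $P$ and $Q$, so the same conclusions hold on $B$. For hypersurfaces in projective space, the theorem covers an open set of heights around the Fermat family.

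\begin{cor}\label{cor}
Let $M=\{a\in\Z^{d+2}\mid\sum a_i=0\}$ and $P=\{a\in M_\R\mid a_i\le1\text{ for all }i\}$. There is $\epsilon_d>0$ such that the conclusions of Theorem~\ref{main} hold for $(P,Q_\lambda)$ whenever $\max|\lambda-1|<\epsilon_d$.
\end{cor}

\begin{rmk}
Further stable pairs can be found in \cite{Li24, AH23}. If $P=Q=[-1,1]^{d+1}$, then $T$ is the identity and $g$ is the flat metric on the surface of the cube, with cone angle $3\pi/2$ along the $(d-2)$-faces. Thus the dimension in (4) is optimal.

The closest earlier results are the regularity theorems of \cite{AH23, AHJMM25} for symmetric data such as the standard simplex. There, symmetry fixes the singular set and reduces the problem to transport between convex domains, and no novelty is claimed here for those cases. For general stable pairs, the best result known to us is the one that follows from \cite{Moo15}: smoothness in the open facets outside a closed $\mathcal H^{d-1}$-null set. For $d=2$, the collapse of K3 surfaces is understood by hyperk\"ahler methods \cite{GW00, OO21}. Theorem~\ref{main} is a statement about the real Monge--Amp\`ere space. The conjecture of \cite{KS01, GW00} also asserts Gromov--Hausdorff convergence of the Ricci-flat metrics. We do not prove that, and we say nothing about unstable pairs.

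The starting idea is taken from Kim and Kitagawa \cite{KK14}. They exclude a singular point by an Aleksandrov estimate that counts only the slopes lying in the target, and ignores those lying in its holes (\cite[Lemma 3.4]{KK14}, which builds on \cite{Caf90, FK10}). In our setting, projecting several facets to one chart creates creases whose slopes carry no target mass, and we count slopes in a single facet of $Q$. The new difficulty is that the base slope may lie on several facets, so the facet and the chart have to be chosen according to the scale. The distinction between outer and inner contact points on convex hypersurfaces goes back to Gangbo and McCann \cite{GM00}. We also use Minty's parametrization of monotone sets \cite{Min62} and a version of Pogorelov's test function \cite{Pog78}.
\end{rmk}

Throughout, $F^\circ$ denotes the relative interior of a face $F$, and $L_F$ the linear space parallel to it. A \emph{ridge} is a face of dimension $d-1$.

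\section{Definitions and preliminaries}\label{sec:prelim}

We collect here the facts about polytopes and convex potentials that will be needed. General references are \cite{Vil09, Fig17}. Every statement has a counterpart with $P$ and $Q$ exchanged, which we use without further comment.

On a facet $\sigma$, the measure $\mu$ is the Lebesgue measure for which $M\cap L_\sigma$ has covolume one. We write $|\cdot|$ for Lebesgue measure normalized in this way on any $d$-dimensional space with a lattice.

\begin{defin}\label{def:stable}
Write $\sigma\sim\tau$ if $\ip{m_\tau}{n_\sigma}=1$. The pair $(P,Q)$ is \emph{stable} if some maximizer $\gamma$ of \eqref{OT} is concentrated on $\bigcup_{\sigma\sim\tau}\sigma\times\tau$.
\end{defin}

\noindent\textbf{Projections.} Let $\pi_\tau:M_\R\to M_\R/\R m_\tau=L_\tau^*$ be the quotient map and put $A_\tau:=\bigcup_{\sigma\sim\tau}\sigma$. Define $\pi_\sigma$ and $B_\sigma$ likewise. By \eqref{refl} and integrality, $\sigma\sim\tau$ if and only if $\ip{m_\tau}{n_\sigma}>0$. Hence $A_\tau$ consists of the points at which lines with direction $m_\tau$ leave $P$. If $\sigma\sim\tau$, then $M=\Z m_\tau\oplus(M\cap L_\sigma)$, so $M\cap L_\sigma$ and $N\cap L_\tau$ are dual lattices. Therefore
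\begin{equation}\label{proj}
\pi_\tau:A_\tau\to\pi_\tau P\ \text{ is a measure preserving homeomorphism.}
\end{equation}

\noindent\textbf{Potentials.} By Kantorovich duality \cite[Theorem 5.10]{Vil09}, there are functions
\[
\phi(m)=\max_{n\in B}\{\ip mn-\psi(n)\},\qquad \psi(n)=\max_{m\in A}\{\ip mn-\phi(m)\}
\]
such that every maximizer of \eqref{OT} is concentrated on the zero set of
\[
E(m,n):=\phi(m)+\psi(n)-\ip mn .
\]
The formulas define $\phi$ and $\psi$ on all of $M_\R$ and $N_\R$. For $n\in B$, the function $E(\cdot,n)$ is convex and nonnegative. Since the slopes of $\phi$ lie in $Q$,
\begin{equation}\label{up}
t\mapsto E(m+tm_\tau,n)\ \text{ is nonincreasing if }n\in\tau .
\end{equation}
We will often use the identity
\begin{equation}\label{id}
\ip{m'-m}{n'-n}=E(m',n)+E(m,n')-E(m,n)-E(m',n').
\end{equation}

\begin{defin}
The \emph{outer contact set} is $\Gamma:=\{E=0\}\cap\bigcup_{\sigma\sim\tau}\sigma\times\tau$.
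\end{defin}

For a stable pair, $\gamma$ is concentrated on the compact set $\Gamma$, so $\Gamma$ projects onto $A$ and onto $B$. If $(m,n)\in\Gamma$ and $m\in\sigma^\circ$, then $n\in B_\sigma$.

\begin{defin}
A \emph{Monge--Amp\`ere chart} consists of a homeomorphism $x$ from an open set $U\subset A$ onto an open subset of $\R^d$, and a smooth function $u$ on $x(U)$ with $D^2u>0$ and $\det D^2u=1$. We require, for each facet $\sigma$, that $x$ and $u\circ x-\phi$ be affine on $U\cap\sigma$, and that the linear part of $x$ there map $M\cap L_\sigma$ onto $\Z^d$.
\end{defin}

\begin{rmk}\label{compat}
Any two such charts are compatible. Indeed, the transition map is a piecewise affine homeomorphism, and on each piece it matches the two Hessians. The linear parts on two adjacent pieces agree along the wall between them, and at a point of that wall they are isometries between the same two inner products. So they are equal or differ by a reflection, and injectivity excludes a reflection. The transition map is therefore locally integral affine. A covering by Monge--Amp\`ere charts thus defines an integral affine structure and a smooth metric $g=D^2u$; this is what we mean by a \emph{Monge--Amp\`ere metric}. Its Riemannian volume is $\mu$.
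\end{rmk}

The only regularity theorem we quote is the following classical one.

\begin{thm}[see {\cite[Chapter 3]{Fig17}}]\label{smooth}
Let $u$ be a strictly convex $C^1$ function on an open convex subset of $\R^d$, and suppose $|\nabla u(X)|=|X|$ for all Borel sets $X$. Then $u$ is smooth and $\det D^2u=1$.
\end{thm}

Finally we record three elementary facts about convex bodies.

\begin{lem}\label{convex}
Let $\Sigma\subset\R^d$ be a convex body.
\begin{enumerate}
\item There are a point $x$ and a centered ellipsoid $\mathcal B$ with $x+\mathcal B\subset\Sigma\subset x+d\mathcal B$.
\item A subset of $\Sigma$ of diameter $\epsilon$ has measure at most $d\epsilon|\Sigma|/\diam\Sigma$.
\item If $\mathcal B$ is a centered ellipsoid, $x+\mathcal B\subset\Sigma$ and $|\Sigma|\le\Lambda|\mathcal B|$, then $\Sigma\subset x+C(d)\Lambda\mathcal B$.
\end{enumerate}
\end{lem}
\begin{proof}
The first is John's lemma. For the second, note that every cross section orthogonal to a diameter has area at most $d|\Sigma|/\diam\Sigma$. For the third, consider the volume of the convex hull of $x+\mathcal B$ and a point of $\Sigma$.
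\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

Until the proof of the corollary, $(P,Q)$ is a stable pair. We prove five intermediate results. The first rules out nontrivial contact sets at every point of $B$, including the points of its lower dimensional faces. For $\eta\in N_\R$ and $S\subset M_\R$, write $\osc_S\eta$ for the oscillation of $\ip{\cdot}{\eta}$ on $S$.

\begin{prop}\label{homeo}
The set $\Gamma$ is the graph of a homeomorphism $T:A\to B$, and $T_\#\mu=\nu$.
\end{prop}
\begin{proof}
Fix $n\in B$ and let $S_h:=\{m\in P\mid E(m,n)\le h\}$. These convex compact sets decrease to $S_0\ne\emptyset$ as $h\downarrow0$. By \eqref{up}, $\pi_\tau S_h=\pi_\tau(S_h\cap A_\tau)$ whenever $n\in\tau$.

We claim that $\pi_\tau S_0$ is a point for every facet $\tau\ni n$. Suppose instead that the family $\mathcal T$ of facets $\tau\ni n$ for which this fails is nonempty. Below, $h>0$ is small and the constants $c,C$ do not depend on $h$.

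\emph{Step 1: choosing a facet of $P$.} Let $\mathcal F$ be the family of facets $\sigma$ such that $n\in B_\sigma$ and $S_0\cap\sigma$ has more than one point. Let $\tau\in\mathcal T$. The convex body $\pi_\tau S_h$ has diameter bounded below, and is the union of the sets $\pi_\tau(S_h\cap\sigma)$ with $\sigma\sim\tau$. Those with $\sigma\notin\mathcal F$ have diameter tending to zero. By Lemma~\ref{convex}(2), they cover at most half of $\pi_\tau S_h$. Thus $\mathcal F\neq\emptyset$. Choose $\sigma\in\mathcal F$ maximizing $V:=\mu(S_h\cap\sigma)$. Then $V>0$ and
\begin{equation}\label{vol}
\mu(S_h\cap A_\tau)=|\pi_\tau S_h|\le CV\qquad\text{for all }\tau\in\mathcal T .
\end{equation}
Since $\pi_\tau$ is injective on $\sigma$ when $\sigma\sim\tau$, every facet $\tau\ni n$ with $\sigma\sim\tau$ belongs to $\mathcal T$.

\emph{Step 2: choosing a facet of $Q$.} We find $\tau\in\mathcal T$ and a compact set $W\subset\tau-n$ with
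\begin{equation}\label{W}
|W|\ge cV,\qquad \osc_{S_h}\eta\le h/4\quad\text{for all }\eta\in W .
\end{equation}
Take a centered ellipsoid $\mathcal B\subset L_\sigma$ and a point $m_h$ with $m_h+\mathcal B\subset S_h\cap\sigma\subset m_h+d\mathcal B$. Suppose $m\in m_h+\frac12\mathcal B$, $n'\in B$ and $E(m,n')=0$. By \eqref{id}, $\ip{m'-m}{n'-n}\le h$ for all $m'\in S_h$. The choice $m'=2m-m_h$ gives $\ip{m-m_h}{n'-n}\le h$. Adding the two inequalities, we see that $n'$ lies in the convex set
\[
K:=\{n'\in Q\mid \ip{m'-m_h}{n'-n}\le2h\text{ for all }m'\in S_h\}.
\]
So $\gamma$ sends $m_h+\frac12\mathcal B$ into $K\cap B_\sigma$, and $|\pi_\sigma K|\ge cV$ by \eqref{proj}.

For $\theta\in(0,1)$, let $K_\theta$ be obtained from $n+\theta(K-n)\subset Q$ by moving each point in the direction $n_\sigma$ until it reaches $B_\sigma$. Since $\ip{m'-m_h}{n_\sigma}\le0$ for $m'\in P$, we have
\begin{equation}\label{Ktheta}
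\ip{m'-m_h}{n'-n}\le2\theta h\quad(m'\in S_h,\ n'\in K_\theta),\qquad \nu(K_\theta)\ge c\theta^dV .
\end{equation}
Now $n\in B_\sigma$ and $(\pi_\sigma|_{B_\sigma})^{-1}$ is continuous. Hence, for $\theta$ small independently of $h$, the set $K_\theta$ is covered by facets $\tau\ni n$ with $\sigma\sim\tau$. Choose one carrying the largest part of $\nu(K_\theta)$, and let $W:=(K_\theta\cap\tau)-n$.

By Step 1, $\tau\in\mathcal T$. So \eqref{vol} and Lemma~\ref{convex}(3) give $\pi_\tau S_h\subset\pi_\tau(m_h+C_1\mathcal B)$, with $C_1$ independent of $h$ and $\theta$. Each $\eta\in W$ lies in $L_\tau$, so $\ip\cdot\eta$ factors through $\pi_\tau$. Also $|\ip\cdot\eta|\le2\theta h$ on $\mathcal B$ by \eqref{Ktheta}. Thus $\osc_{S_h}\eta\le4C_1\theta h$, and \eqref{W} follows on fixing $\theta$ small.

\emph{Step 3: counting slopes in $\tau$.} Pass to a sequence $h\to0$ along which $\tau$ is fixed. The set $\tau-n$ spans $L_\tau$, so it contains a vector $\xi$ with $\ell:=\osc_{S_0}\xi>0$. Let $m_\xi$ maximize $\ip\cdot\xi$ on $S_0$. Then
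\[
\delta(h):=\max_{m\in S_h}\ip{m-m_\xi}{\xi}\to0 .
\]
Fix an integer $J$ and consider the sets
\[
W_j:=n+\tfrac12\big(W+jh\ell^{-1}\xi\big),\qquad j=1,\dots,J .
\]
For small $h$ they lie in $\tau$, by convexity. They are pairwise disjoint, since a difference of two elements of $W$ has oscillation at most $h/2$ on $S_0$, while $h\ell^{-1}\xi$ has oscillation $h$.

Let $n'\in W_j$, and let $m\in P$ satisfy $E(m,n)=h$. For small $h$, \eqref{id} gives
\[
E(m,n')-E(m_\xi,n')=h-\ip{m-m_\xi}{n'-n}\ge h-\frac h8-\frac{Jh\,\delta(h)}{2\ell}>0 .
\]
A segment from $m_\xi$ to a point of $P\setminus S_h$ contains such a point $m$. By convexity, all minimizers of $E(\cdot,n')$ on $P$ therefore lie in $S_h$. Consequently all the mass that $\gamma$ sends to $\bigcup_jW_j$ comes from $S_h\cap A_\tau$. By \eqref{W} and \eqref{vol}, $2^{-d}JcV\le CV$. This is false for large $J$, which proves the claim.

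If $n$ lies in only one facet $\tau$, the fiber of $\Gamma$ over $n$ is $S_0\cap A_\tau$, and this is a point by the claim and \eqref{proj}. If $n$ lies in two facets, their normals are independent, so $S_0$ itself is a point. By symmetry, the fibers of $\Gamma$ over $A$ are points too. As $\Gamma$ is compact, it is the graph of a homeomorphism. Finally, $T_\#\mu=\nu$ because $\gamma$ is concentrated on $\Gamma$.
\end{proof}

By continuity, $T\sigma\subset B_\sigma$ and $T^{-1}\tau\subset A_\tau$ for all closed facets. If $m,m'\in\sigma$ and $E(m,Tm')=0$, it follows that $(m,Tm')\in\Gamma$, so $m=m'$. Together with \eqref{id}, this shows that for distinct points $m,m'$ of one facet,
\begin{equation}\label{strict}
E(m,Tm')>0\quad\text{and}\quad\rho(m,m'):=\ip{m-m'}{Tm-Tm'}>0 .
\end{equation}

We can now define the singular set. Let $F(m)$ be the smallest face of $P$ containing $m$, and $G(m)$ the smallest face of $Q$ containing $Tm$. Call a pair of faces $F\subset A$, $G\subset B$ \emph{singular} if neither is a facet and the pairing on $L_F\times L_G$ has rank at most $d-2$. Put
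\[
Z:=\bigcup_{(F,G)\text{ singular}}F\cap T^{-1}G,\qquad A_0:=A\setminus Z .
\]
The set $Z$ is compact. Subfaces of a singular pair form a singular pair, so $m\in Z$ if and only if $(F(m),G(m))$ is singular. We call an open neighborhood $U$ of $m_0$ \emph{adapted} if $F(m_0)\subset F(m)$ and $G(m_0)\subset G(m)$ for all $m$ in the closure of $U$. All small neighborhoods are adapted.

A ridge of $P$ may be mapped onto a ridge of $Q$, as happens for the cube. The main point of the next result is that such walls are not singular.

\begin{prop}\label{charts}
Every $m_1\in A_0$ lies in a Monge--Amp\`ere chart in which $Tm$ is a piecewise affine function of $\nabla u$.
\end{prop}
\begin{proof}
Let $n_1=Tm_1$. There are three cases.

\emph{Case 1: $m_1\in\sigma^\circ$.} For $m\in\sigma^\circ$, the covector $\pi_\sigma Tm$ is a subgradient of $\phi|_\sigma$ at $m$. The map $\pi_\sigma T$ is continuous, injective and measure preserving on $\sigma$, because $T\sigma\subset B_\sigma$. Thus $\phi$ is $C^1$ and strictly convex on $\sigma^\circ$, and Theorem~\ref{smooth} applies.

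\emph{Case 2: $n_1\in\tau^\circ$.} In the same way, $\psi$ is a smooth solution on $\tau^\circ$ with gradient $\pi_\tau T^{-1}$. Take $x=\pi_\tau$ on $T^{-1}\tau^\circ$, and let $u$ be the Legendre transform of $\psi|_\tau$ with origin $n_1$. Then $u(\pi_\tau m)=\phi(m)-\ip m{n_1}$. Every facet meeting $T^{-1}\tau^\circ$ satisfies $\sigma\sim\tau$, so this is a Monge--Amp\`ere chart. Note that $T$ carries its metric to $D^2\psi$.

\emph{Case 3: $F=F(m_1)$ and $G=G(m_1)$ are ridges, and the pairing on $L_F\times L_G$ is nondegenerate.} Write $F=\sigma_+\cap\sigma_-$ and $G=\tau_+\cap\tau_-$. Since $n_1\in B_{\sigma_\pm}$ and $m_1\in A_{\tau_\pm}$, each of these four facets is related by $\sim$ to one of the two on the other side. We may therefore label them so that $\sigma_+\sim\tau_+$ and $\sigma_-\sim\tau_-$. Put
\[
a:=\ip{m_{\tau_+}}{n_{\sigma_-}}\le1,\qquad b:=\ip{m_{\tau_-}}{n_{\sigma_+}}\le1 .
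\]
Nondegeneracy says that $ab\ne1$. Let
\[
r_+:=\frac{b\,m_{\tau_+}-m_{\tau_-}}{1-ab},\qquad r_-:=\frac{a\,m_{\tau_-}-m_{\tau_+}}{1-ab},
\]
so that $\ip{r_\pm}{n_{\sigma_\pm}}=0$ and $\ip{r_\pm}{n_{\sigma_\mp}}=-1$. Likewise take $s_\pm$ in the span of $n_{\sigma_+},n_{\sigma_-}$ with $\ip{m_{\tau_\pm}}{s_\pm}=0$ and $\ip{m_{\tau_\mp}}{s_\pm}=-1$. Parametrize $A$ near $m_1$ and $B$ near $n_1$ by
\[
m=m_1+x'+|x_d|\,r_i,\qquad n=n_1+y'+|y_d|\,s_j ,
\]
where $x'\in L_F$, $y'\in L_G$, and $i,j$ are the signs of $x_d,y_d$. A direct computation gives
\begin{equation}\label{wall}
\ip{m-m_1}{n-n_1}=\ip{x'}{y'}+\ip{m_{\tau_j}}{n_{\sigma_i}}\frac{x_dy_d}{1-ab}.
\end{equation}

Suppose $ab>1$. Then $a,b<0$, so near $m_1$ the map $T$ sends $\sigma_+$ into $\tau_+$. Taking $x'=0$, $x_d>0$ and $n=Tm$ makes \eqref{wall} nonpositive, contrary to \eqref{strict}. Hence $ab<1$.

Next we check that $M\cap L_{\sigma_+}$ and $M\cap L_{\sigma_-}$ define the same lattice in the coordinates $x=(x',x_d)$. If $a=1$, then by \eqref{wall} both are dual to $N\cap L_{\tau_+}$ under the nondegenerate form
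\[
[x,y]:=\ip{x'}{y'}+\frac{x_dy_d}{1-ab}.
\]
If $b=1$, the same holds with $\tau_-$. Otherwise $a,b\le0$, so $ab=0$ and $r_\pm\in M$, and both lattices equal $(M\cap L_F)\times\Z$. We identify this common lattice with $\Z^d$.

Put $u(x):=E(m,n_1)$ and $v(y):=E(m_1,n)$. By \eqref{refl}, the right side of \eqref{wall} is at least $[x,y]$. Equality holds when $n=Tm$: if then $x_dy_d<0$, both points lie in open facets, so $\sigma_i\sim\tau_j$. Thus \eqref{id} yields
\[
u(x)+v(y)\ge[x,y],\qquad\text{with equality when }n=Tm .
\]
On a small ball, $u$ is therefore convex, with a subgradient $[\cdot,y(x)]$ that is continuous and injective in $x$. So $u$ is $C^1$ and strictly convex. Its gradient preserves measure off $\{x_d=0\}$, by Case 1. It maps $\{x_d=0\}$ to a null set, since $\nu(TF)=\mu(F)=0$. Theorem~\ref{smooth} completes the proof.
\end{proof}

By Remark~\ref{compat}, we now have an integral affine structure and a Monge--Amp\`ere metric $g$ on $A_0$. The following lemma bounds its distance from above.

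\begin{lem}\label{upper}
The set $A_0$ is connected. Its inclusion into the completion $\hat A$ of $(A_0,g)$ extends to a continuous surjection $\iota:A\to\hat A$, and
\begin{equation}\label{dist}
\dist_g(\iota m,\iota m')^2\le\rho(m,m')\qquad\text{whenever $m,m'$ lie in one facet.}
\end{equation}
\end{lem}
\begin{proof}
Let $F$ be a ridge and $(F,G)$ a singular pair. Some nonzero $\zeta\in L_F$ annihilates $L_G$. By \eqref{strict}, the closed set $F\cap T^{-1}G$ meets each line parallel to $\zeta$ at most once, so it is nowhere dense in $F$. Hence $A_0\cap F$ is dense in $F$. As $A_0$ is open and contains the open facets, it is connected.

For $m,m'\in\sigma^\circ$, the Cauchy--Schwarz inequality bounds the squared length of the segment between them by
\[
\int_0^1\frac{d^2}{dt^2}\phi(m+t(m'-m))\,dt=\rho(m,m').
\]
So the inclusion of $\sigma^\circ$ extends to a continuous map $\iota_\sigma:\sigma\to\hat A$ satisfying \eqref{dist}, which is the identity on $\sigma\cap A_0$. By density, these maps agree on common ridges. Any two facets through a point are joined by a chain of facets sharing ridges through that point. The maps therefore glue to a continuous map $\iota$. Its image is compact and dense, so it is all of $\hat A$.
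\end{proof}

It remains to show that $\iota$ is injective, which requires a lower bound for lengths near $Z$. We will obtain one from a maximum principle, and we first show that $Z$ has zero capacity. From now on, gradients and Laplacians without further qualification are taken with respect to $g$.

\begin{lem}\label{capacity}
Every bounded, nonnegative, locally Lipschitz, weakly subharmonic function on $(A_0,g)$ is constant.
\end{lem}
\begin{proof}
We construct continuous functions $\chi:A\to[0,1]$, locally Lipschitz on $A_0$ and equal to $1$ near $Z$, with $\|\chi\|^2:=\int(\chi^2+|\nabla\chi|^2)\,d\mu$ arbitrarily small.

The open sets $\Omega=\sigma^\circ\cap T^{-1}\tau^\circ$ with $\sigma\sim\tau$ cover $A$ up to a null set. Fix one of them. For $\xi\in N_\R$, put $\bar\xi:=\xi-\ip{m_\tau}{\xi}n_\sigma\in L_\tau$. On $\Omega$, the function $f(m)=\ip m\xi$ differs by a constant from $(\partial_{\bar\xi}\psi)(Tm)$, and $|\nabla f|^2=(\partial^2_{\bar\xi}\psi)(Tm)$. Integrating along lines parallel to $\bar\xi$, on which $\partial_{\bar\xi}\psi$ is monotone, we get
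\begin{equation}\label{energy}
\int_X|\nabla f|^2d\mu\le C\,(\osc_Xf)\,\mathcal H^{d-1}\big(\text{projection of $TX$ along }\bar\xi\big)
\end{equation}
for Borel sets $X\subset\Omega$. Here $\mathcal H^{d-1}$ is Euclidean, and the left side vanishes if $\bar\xi=0$. The symmetric estimate holds for $f(m)=\ip\zeta{Tm}$, with $X$ projected along $\bar\zeta:=\zeta-\ip\zeta{n_\sigma}m_\tau\in L_\sigma$.

Fix $m_0\in Z$, and let $n_0=Tm_0$, $F=F(m_0)$ and $G=G(m_0)$. Let $U$ be an adapted neighborhood of $m_0$. We choose finite sets $\Xi\subset L_F^\perp$ and $\Xi'\subset L_G^\perp$ as follows.
\begin{itemize}
\item If neither $F$ nor $G$ is a ridge, they are bases of these spaces.
\item If $G$ is a ridge, $\Xi'$ is a basis and $\Xi$ consists of one nonzero vector of $L_G\cap L_F^\perp$. Such a vector exists because $(F,G)$ is singular.
\item If only $F$ is a ridge, we make the previous choice with the roles exchanged.
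\end{itemize}
The function
\[
R(m):=\max_{\xi\in\Xi,\ \zeta\in\Xi'}\max\big\{|\ip{m-m_0}\xi|,\ |\ip\zeta{Tm-n_0}|\big\}
\]
vanishes on $F\cap T^{-1}G$ and is positive almost everywhere. We claim that
\begin{equation}\label{R}
\int_{U\cap\{R\le\epsilon\}}|\nabla R|^2d\mu\le C\epsilon^2 .
\end{equation}
By \eqref{energy}, it suffices to show that the relevant projections have measure at most $C\epsilon$ for $X=\Omega\cap U\cap\{R\le\epsilon\}$. If $X\neq\emptyset$, then $\sigma\supset F$ and $\tau\supset G$.

In the first case, $X$ and $TX$ lie within distance $C\epsilon$ of affine subspaces of dimension at most $d-2$, and the bound is immediate. In the second case, $TX$ lies in a slab of width $C\epsilon$ parallel to $G$, and $\bar\xi=\xi\in L_G$ is parallel to that slab. Also $X$ lies in $\sigma\cap\{|\ip{m-m_0}\xi|\le\epsilon\}$. This is a slab of width $C\epsilon$, because $0\ne\xi\in L_\tau=L_\sigma^*$. It is parallel to $\bar\zeta$, because $\bar\zeta$ annihilates $L_G$. The third case is symmetric, and \eqref{R} follows.

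Let $\chi_J$ be the average of the functions $\min\{1,(2-2^jR)_+\}$ over $J\le j<2J$. Their gradients have essentially disjoint supports, so $\int_U|\nabla\chi_J|^2d\mu\le C/J$ by \eqref{R}. Also $\chi_J\to0$ almost everywhere. Let $\beta:A\to[0,1]$ be the restriction of a smooth function on $M_\R$, supported in $U$ and equal to $1$ on a neighborhood $U'$ of $m_0$. By \eqref{energy}, $\|\beta\|<\infty$. Hence $\|\beta\chi_J\|\to0$, and $\beta\chi_J=1$ near $U'\cap F\cap T^{-1}G$.

Countably many sets of the form $U'\cap F\cap T^{-1}G$ cover $Z$. Given $\delta>0$, choose for the $i$th of them a cutoff as above with norm less than $2^{-i}\delta$. By compactness, the maximum $\chi$ of finitely many of these cutoffs equals $1$ near $Z$, and $\|\chi\|<\delta$.

Now let $\Phi$ be as in the statement. Testing with $(1-\chi)^2\Phi$, which has compact support in $A_0$, gives
\[
\int(1-\chi)^2|\nabla\Phi|^2d\mu\le4\sup\Phi^2\int|\nabla\chi|^2d\mu .
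\]
Letting $\|\chi\|\to0$ and using Fatou's lemma, we find $\nabla\Phi=0$. Since $A_0$ is connected, $\Phi$ is constant.
\end{proof}

The last ingredient is a second derivative bound for $\psi$ in directions tangent to a face. Pogorelov's argument cannot be applied directly, since his test function might be unbounded near $Z$. We work instead with a negative power of the second derivative, which is superharmonic and nonnegative.

\begin{prop}\label{gradient}
Let $m_0\in A$ and $\xi\in L_{G(m_0)}$. Then $f(m):=\ip{m-m_0}\xi$ has bounded gradient on the intersection of $A_0$ with a neighborhood of $m_0$.
\end{prop}
\begin{proof}
Let $U$ be a small adapted neighborhood of $m_0$ on which $f^2\le1/4$, and put $w(m):=E(m_0,Tm)$.

The functions $f$ and $w$ are smooth near each $m_1\in U\cap A_0$. We check this in the three cases of Proposition~\ref{charts}. In Case 1, $f$ is affine, and since $m_0\in\sigma$ we have $w=\phi(m_0)-\phi+\partial_{m-m_0}\phi$. In Case 2, regard them as functions of $n\in\tau^\circ$; then $w$ is $\psi$ minus an affine function and $f=\partial_\xi w$. In Case 3, we have $\xi\in L_{G(m_1)}$ and $m_1-m_0\in L_{F(m_1)}$. So, up to constants, $f=\ip{x'}\xi$ and $w=[x,y]-u(x)+\ip{m_1-m_0}{y'}$, where $y$ is a linear function of $\nabla u$.

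Let $q:=|\nabla f|^2$ and $s:=1/(d-1)$. We claim that on $U\cap A_0$,
\begin{equation}\label{pde}
\Delta w=d,\qquad\Delta f=0,\qquad\Delta q^{-s}\le0\ \text{ where }q>0 .
\end{equation}
By continuity it is enough to check this in Case 2, in linear coordinates on $\tau$. There $g=D^2w$ and $\det D^2w$ is constant, so $\Delta=w^{ij}\partial_{ij}$ and $q=w_{\xi\xi}$. The first two identities follow at once. For the third, choose coordinates with $D^2w=I$ at the given point and $\xi$ a multiple of $e_1$. Differentiating the equation gives $\sum_iw_{1ii}=0$ and
\[
\Delta w_{11}=\sum_{i,j}w_{1ij}^2\ge(1+s)w_{111}^2+2\sum_{i>1}w_{11i}^2\ge(1+s)|\nabla w_{11}|^2 .
\]
Thus $q\Delta q\ge(1+s)|\nabla q|^2$, which is the third assertion.

By \eqref{strict}, $w>0$ on $\partial U$. Fix $0<h<\min\{1,\min_{\partial U}w\}$, and set
\[
\omega:=(h-w)_+,\qquad\Theta:=\omega^2e^{f^2}\le2\omega^2\qquad\text{on }U .
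\]
Where $\omega>0$, we use \eqref{pde} and the inequality $|X+Y|^2\ge\frac12|X|^2-|Y|^2$ to get
\[
\frac{\Delta\Theta}{\Theta}=-\frac{2d}{\omega}-\frac{2|\nabla\omega|^2}{\omega^2}+2q+\Big|\frac{2\nabla\omega}{\omega}+2f\nabla f\Big|^2\ge-\frac{2d}{\omega}+(2-4f^2)q\ge q-\frac{2d}{\omega}.
\]
Define
\[
\Phi:=\Big(\frac{\Theta}{4d}-q^{-s}\Big)_+
\]
on $U\cap A_0\cap\{q>0\}$, and $\Phi:=0$ elsewhere on $A_0$. This function is bounded and locally Lipschitz, and it vanishes near every point of $A_0$ where $q=0$ or $\omega=0$. Where $\Phi>0$, we have $q>(2d/\omega^2)^{d-1}\ge2d/\omega$, hence $\Delta\Theta\ge0$ and $\Delta\Phi\ge0$. So $\Phi$ is weakly subharmonic on $A_0$. It vanishes outside $U$, and Lemma~\ref{capacity} gives $\Phi\equiv0$. Thus $q\le(4d/\Theta)^{d-1}$ where $\Theta>0$. Since $\Theta$ is continuous and $\Theta(m_0)=h^2$, the proposition follows.
\end{proof}

We can now assemble the proof of the theorem.

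\begin{proof}[\bf Proof of Theorem~\ref{main}]
Part (1) is Proposition~\ref{homeo}. Part (2) follows from Proposition~\ref{charts}, Remark~\ref{compat} and Lemma~\ref{upper}.

For (3), it remains to prove that $\iota$ is injective. Suppose $\iota m=\iota m'$ with $m\ne m'$. Then there are paths $c_k$ in $A_0$ whose $g$-lengths tend to zero and whose endpoints converge in $A$ to $m$ and $m'$. After passing to a subsequence, their images converge in the Euclidean Hausdorff distance to a compact set $K\supset\{m,m'\}$. Choose $m_0\in K$ maximizing $\dim F(m_0)+\dim G(m_0)$. Let $U$ be an adapted neighborhood of $m_0$ whose closure does not contain $K$. Take it so small that the bound of Proposition~\ref{gradient} holds on its closure for a basis of $L_{G(m_0)}$.

For large $k$, the path $c_k$ has a subpath in the closure of $U$ that starts at a point converging to $m_0$ and ends on $\partial U$. Let $m_1\in K\cap\partial U$ be a limit of these final points. The gradient bound gives
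\[
\ip{m_1-m_0}\xi=0\qquad\text{for all }\xi\in L_{G(m_0)} .
\]
By maximality, $F(m_1)=F(m_0)$ and $G(m_1)=G(m_0)$. So $m_0$ and $m_1$ lie in one facet, and we may take $\xi=Tm_1-Tm_0$. This gives $\rho(m_0,m_1)=0$, contradicting \eqref{strict}.

For (4), let $(F,G)$ be a singular pair. Choose linear maps $X:M_\R\to\R^{d-2}$ and $Y:N_\R\to\R^{d-2}$ with $\ip\zeta\xi=X\zeta\cdot Y\xi$ on $L_F\times L_G$, and put $z(m):=Xm+YTm$. For $m,m'\in F\cap T^{-1}G$, \eqref{dist} gives
\[
|z(m)-z(m')|^2\ge4X(m-m')\cdot Y(Tm-Tm')=4\rho(m,m')\ge4\dist_g(\iota m,\iota m')^2 .
\]
Hence $\iota(F\cap T^{-1}G)$ is a Lipschitz image of the bounded set $z(F\cap T^{-1}G)$. There are finitely many singular pairs, so the proof is complete.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor}]
We must show that $(P,Q_\lambda)$ is stable. Stability is unaffected by dilations, so we normalize $\mu$ and $\nu$ to be probability measures.

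First let $\lambda\equiv1$. The facets of $P$ are $\sigma_i=\{a_i=1\}$, with normals $e_i\in\Z^{d+2}/\Z(1,\dots,1)$. The points of $B$ are $n=\sum b_ie_i$ with $\sum b_i=1$ and $\min b_i=0$. The facets of $Q_1$ are $\tau_j=\{b_j=0\}$, and $\sigma_i\sim\tau_j$ exactly when $i\ne j$.

By averaging and conjugating, we may choose potentials that are invariant under permutations. Suppose $(a,n)\in A\times B$ and $E(a,n)=0$. Applying \eqref{id} to this pair and its image under a transposition gives $(a_i-a_j)(b_i-b_j)\ge0$. So $a$ and $b$ can be put in decreasing order simultaneously, and $(a,n)\in\sigma_i\times\tau_j$, where $i$ is the first index and $j$ the last. Thus $(P,Q_1)$ is stable, and the zero set of $E$ in $A\times B$ equals $\Gamma$.

By Proposition~\ref{homeo}, this set is the graph of an equivariant map $T$, so $a_i=a_j$ implies $b_i=b_j$ on it. It follows that
\begin{equation}\label{positive}
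E(a,n)=0\ \text{ and }\ a_i=1\quad\Longrightarrow\quad b_i=\max_jb_j>0 .
\end{equation}
Moreover, any potential has gradient $\pi_\sigma T$ on $\sigma^\circ$, so the potentials are unique up to an additive constant.

Now suppose that $\lambda_k\to1$ and that each $(P,Q_{\lambda_k})$ is unstable. Along a subsequence, there are an index $i$, a lattice point $a'\in P\setminus\{0\}$ with $a_i'\ne1$, and points $(m_k,n_k)$ in the supports of maximizers, such that $m_k\in\sigma_i$ and $\ip{a'}{n_k}=\lambda_k(a')$. The polytopes $Q_{\lambda_k}$ and their boundary measures converge to those for $\lambda\equiv1$. The potentials are uniformly Lipschitz, so after normalization a subsequence converges to potentials for $(P,Q_1)$. A limit point $(a,n)$ of $(m_k,n_k)$ therefore satisfies $E(a,n)=0$, $a_i=1$ and $\sum_ja'_jb_j=1$. Since $a'_j\le1$ for all $j$, \eqref{positive} forces $a'_i=1$, a contradiction.
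\end{proof}

\begin{thebibliography}{99}
\bibitem{AH23} R. Andreasson and J. Hultgren, \emph{Solvability of Monge--Amp\`ere equations and tropical affine structures on reflexive polytopes}, arXiv:2303.05276.
\bibitem{AHJMM25} R. Andreasson, J. Hultgren, M. Jonsson, E. Mazzon and N. McCleerey, \emph{Regularity of the solution to a real Monge--Amp\`ere equation on the boundary of a simplex}, Int. Math. Res. Not. (2025).
\bibitem{Caf90} L. A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, Ann. of Math. 131 (1990), 129--134.
\bibitem{Fig17} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, 2017.
\bibitem{FK10} A. Figalli and Y.-H. Kim, \emph{Partial regularity of Brenier solutions of the Monge--Amp\`ere equation}, Discrete Contin. Dyn. Syst. 28 (2010), 559--565.
\bibitem{GM00} W. Gangbo and R. J. McCann, \emph{Shape recognition via Wasserstein distance}, Quart. Appl. Math. 58 (2000), 705--737.
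\bibitem{GW00} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000), 475--546.
\bibitem{HJMM24} J. Hultgren, M. Jonsson, E. Mazzon and N. McCleerey, \emph{Tropical and non-Archimedean Monge--Amp\`ere equations for a class of Calabi--Yau hypersurfaces}, Adv. Math. 439 (2024).
\bibitem{KK14} Y.-H. Kim and J. Kitagawa, \emph{Prohibiting isolated singularities in optimal transport}, arXiv:1404.1090.
\bibitem{KS01} M. Kontsevich and Y. Soibelman, \emph{Homological mirror symmetry and torus fibrations}, in Symplectic geometry and mirror symmetry, World Scientific, 2001, 203--263.
\bibitem{Li22} Y. Li, \emph{Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family}, Acta Math. 229 (2022), 1--53.
\bibitem{Li24} Y. Li, \emph{Metric SYZ conjecture for certain toric Fano hypersurfaces}, Camb. J. Math. 12 (2024).
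\bibitem{Min62} G. J. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962), 341--346.
\bibitem{Moo15} C. Mooney, \emph{Partial regularity for singular solutions to the Monge--Amp\`ere equation}, Comm. Pure Appl. Math. 68 (2015), 1066--1084.
\bibitem{OO21} Y. Odaka and Y. Oshima, \emph{Collapsing K3 surfaces, tropical geometry and moduli compactifications of Satake, Morgan--Shalen type}, MSJ Memoirs 40, 2021.
\bibitem{Pog78} A. V. Pogorelov, \emph{The Minkowski multidimensional problem}, Winston, 1978.
\bibitem{Vil09} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.
\end{thebibliography}
\end{document}
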